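\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{introtheorem}{Theorem}
\newtheorem*{reftheorem}{Theorem}
\newtheorem*{kaklemma}{Kakeya Lemma}
\newtheorem*{deglemma}{Degree Reduction Lemma}
\newtheorem*{derlemma}{Derivative Lemma}
\newtheorem*{riglemma}{Rigidity Lemma}
\newtheorem*{chainlemma}{Chain Lemma}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\dist}{dist}
\title{An inverse theorem for the multilinear Kakeya inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By the multilinear Kakeya inequality, a set ruled by lines in $k$ independent directions is at least $k$-dimensional. We describe the sets that come close to this bound. At a single scale, they lie near $k$-dimensional algebraic varieties whose degree depends only on the ambient dimension. All losses are polynomial in the excess volume and the transversality parameters. For measures, we prove a dimension gap: a $k$-ruled measure of Hausdorff dimension less than $k+c$ is a mixture of absolutely continuous measures on $k$-dimensional varieties of degree at most $k!$.
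\end{abstract}

\maketitle

Guth \cite{G1} brought Dvir's polynomial method into Euclidean space to prove the endpoint case of the multilinear Kakeya inequality of Bennett, Carbery, and Tao \cite{BCT}. Much of the later work on the polynomial method is guided by a principle that goes beyond this inequality: if tubes are packed very efficiently, then an algebraic variety of low degree should be responsible. In this paper we prove the principle, in every dimension, for transverse tubes whose union is nearly as small as the multilinear inequality permits.

Throughout, $2\le k<n$, and $C$ denotes a constant that depends only on $n$ and may change from line to line. A variety of dimension $k$ and degree $d$ is the set of real points of a complex algebraic set, defined over $\R$, of pure dimension $k$ and degree $d$. We say that $k$ lines or cylinders are $\theta$-transverse if their unit directions satisfy $|u_1\wedge\dots\wedge u_k|\ge\theta$. We begin with the version of our result that is easiest to state.

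\begin{introtheorem}
Let $K\ge2$ and $N\ge1$. Let $E$ be a non-empty set of unit lattice cubes in $[-N,N]^n$, and let $\mathbb T$ be a finite set of cylinders of radius $1$. Assume the following.

1. Each cylinder of $\mathbb T$ meets at least $N/K$ cubes of $E$.

2. Each cube of $E$ meets a cylinder of $\mathbb T$, and at least a fraction $1/K$ of the ordered $k$-tuples of cylinders meeting it are $(1/K)$-transverse.

Then $|E|\ge K^{-C}N^k$. If $|E|\le KN^k$, then there is a variety of dimension $k$ and degree at most $C$ whose $K^C$-neighborhood contains at least $K^{-C}|E|$ cubes of $E$.
\end{introtheorem}

The lower bound is a known consequence of multilinear Kakeya, and the new assertion is the second one. The degree does not depend on $K$, and there is no loss of $N^\epsilon$ or $\log N$. Conversely, the $K^C$-neighborhood of such a variety contains at most $K^CN^k$ unit cubes of $[-N,N]^n$. So the theorem identifies, up to powers of $K$, the reason that a transverse configuration has minimal size.

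Theorem 1 is a relative of the classical fact that a doubly ruled smooth surface in $\R^3$ is part of a plane or a quadric. In higher dimensions there are many more examples. The image of $\R^k$ under the map
$$x\mapsto\Big(\prod_{i\in S}x_i\Big)_{\emptyset\ne S\subset\{1,\dots,k\}}$$
is a Segre variety. It has degree $k!$, and $k$ independent lines pass through each of its points.

Our main estimate is stronger than Theorem 1, because it accounts for almost all of the configuration. We state it in the language of probability. A {\it $K$-ruling} is a random tuple $(Y,L_1,\dots,L_k)$, where $Y\in[-1,1]^n$ and the $L_i$ are $(1/K)$-transverse oriented lines through $Y$. We require that for each $i$ there is a probability measure $m_i$ on lines with
\begin{equation}\tag{$*$}
\mathbb E\,F(L_i,Y)\le K\int\!\!\int_LF(L,y)\,dy\,dm_i(L)\qquad\text{for all Borel }F\ge0,
\end{equation}
where $dy$ is length. This says that the point $Y$ is spread out along each of the lines. No regularity is assumed for the directions of the lines.

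\begin{introtheorem} (Inverse multilinear Kakeya theorem)
Let $K\ge2$ and $0<\delta\le1$. Suppose that the point $Y$ of a $K$-ruling lies in a union of at most $K\delta^{-k}$ cubes of the lattice $\delta\mathbb Z^n$. Then there are at most $K^C$ varieties, each of dimension $k$ and degree at most $C$, so that with probability at least $1-1/K$ the point $Y$ lies within $K^C\delta$ of one of them.
\end{introtheorem}

Because the losses are polynomial and the degree is bounded, Theorem 2 leads to an exact structure theorem for fractal measures. A {\it ruling} is a random tuple $(Y,L_1,\dots,L_k)$, where the $L_i$ are lines through $Y\in\R^n$ with linearly independent directions, and the conditional law of $Y$ given $L_i$ is absolutely continuous with respect to length on $L_i$. For instance, a probability measure with $k$ independent Alberti representations by line segments is the law of the point of a ruling.

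\begin{introtheorem} (Dimension gap)
There is a constant $c=c(n)>0$ with the following property. Suppose that the point $Y$ of a ruling lies in a set of Hausdorff dimension less than $k+c$. Then there is an irreducible variety $V=V(Y)$, of dimension $k$ and degree at most $k!$, so that the following hold almost surely.

1. $V$ contains $L_1,\dots,L_k$, and each one of these lines determines $V$.

2. The conditional law of $Y$ given $V$ is absolutely continuous with respect to $k$-dimensional Hausdorff measure on $V$.
\end{introtheorem}

For $k=2$, this says that a doubly ruled measure in $\R^n$ of dimension less than $2+c$ is a mixture of measures on planes and quadric surfaces. The Segre variety shows that $k!$ cannot be lowered. Random lines through a random point of a $(k+1)$-dimensional cube show that $c\le1$. We expect that $c=1$ is the truth, but we do not prove this, and our constant is small. We also do not obtain new bounds for the dimension of Kakeya sets.

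The closest earlier result is Guth's degree reduction theorem for tubes in $\R^3$ \cite{G2}. For configurations of the size considered in Theorem 1, it gives a surface whose degree is a power of $K$. Guth and Zahl \cite{GZ} and Zahl \cite{Z2} combined polynomial partitioning with multilinear Kakeya to decompose unions of tubes into algebraic grains, and Section 2 below follows the same idea. Katz and Zahl \cite{KZ} used reguli to study tubes in $\R^3$. Zahl \cite{Z1} described the lines near a given hypersurface of bounded degree in $\R^4$. For exact incidences, the structure theory of efficiently packed lines goes back to Guth and Katz \cite{GK}. The recent solutions of the Kakeya problem in dimensions three and four \cite{WZ,O1,O2} give sharp size bounds in those dimensions. The results here are of a different kind, and they hold for all $k$ and $n$.

The main new step is the passage from degree $K^C$ to degree $C$. Taylor approximation cannot do this, since a fixed degree would need a power of $1/\delta$ pieces. Instead we observe that a polynomial, restricted to a nearly ruled graph, nearly solves an overdetermined elliptic system. The solutions of that system form a space that is too small to hold all the polynomials of degree $(k+1)!$, and this forces an algebraic relation. The errors in the system are controlled by derivatives of the same polynomial, which lets us keep the distance to the variety linear in $\delta$.

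\section{Rulings and the multilinear Kakeya estimate}

We use Guth's theorem in $\R^k$, in the following form.

\begin{reftheorem} (Guth \cite{G1})
For $1\le i\le k$, let $T_{i,1},\dots,T_{i,A_i}$ be cylinders of radius $r$ in $\R^k$. Suppose that every choice of one cylinder from each family is $\theta$-transverse. Then
$$\int_{\R^k}\prod_{i=1}^k\Big(\sum_a\chi_{T_{i,a}}\Big)^{\frac1{k-1}}\le Cr^k\theta^{-\frac1{k-1}}\prod_{i=1}^kA_i^{\frac1{k-1}}.$$
\end{reftheorem}

The same inequality holds for finite measures on cylinders, with $A_i$ replaced by the total mass. This follows by taking independent samples and using the law of large numbers and Fatou's lemma.

We always assume $K\ge2$, so that constants can be absorbed into $K^C$. If we condition a $K$-ruling on an event of probability $p$, we get a $(K/p)$-ruling.

Let $\pi$ be the projection onto the first $k$ coordinates, and let $X=\pi Y$. Let $u_i$ be the unit direction of $L_i$. We call a $K$-ruling {\it horizontal} if $|\det(\pi u_1,\dots,\pi u_k)|\ge1/K$. In that case $|\pi u_i|\ge1/K$, and the unit vectors $v_i=\pi u_i/|\pi u_i|$ are $(1/K)$-transverse. By the Cauchy--Binet formula, every $K$-ruling can be split into at most $C$ events, on each of which this determinant is at least $1/(CK)$ after a permutation of the coordinates.

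\begin{kaklemma}
Consider a horizontal $K$-ruling. For any Borel set $A\subset\R^k$ and any Borel sets of lines $\mathcal L_1,\dots,\mathcal L_k$,
$$\PP\big(X\in A,\ L_i\in\mathcal L_i\text{ for all }i\big)^k\le K^C|A|\prod_{i=1}^km_i(\mathcal L_i).$$
\end{kaklemma}

\begin{proof}
Divide $S^{k-1}$ into $K^C$ sets of diameter at most $1/(4kK)$. It suffices to treat the event where $L_i\in\mathcal L_i$ and each $v_i$ lies in a specified one of these sets. We may then assume that all the lines of $\mathcal L_i$ have projected direction in that set and satisfy $|\pi u|\ge1/K$. If the event is non-empty, the $k$ families of projected lines are $1/(2K)$-transverse.

Let $\sigma$ be the law of $X$ restricted to this event. Let $\sigma_r$ be the convolution of $\sigma$ with the normalized indicator function of a ball of radius $r$. By $(*)$, for each $i$,
$$\sigma_r(x)\le CK^2r^{1-k}\,m_i\{L\in\mathcal L_i:\dist(x,\pi L)\le r\}.$$
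We multiply these $k$ inequalities, take the power $1/(k-1)$, and apply Guth's theorem. The powers of $r$ cancel, and we get
$$\|\sigma_r\|_{k/(k-1)}\le K^C\prod_im_i(\mathcal L_i)^{1/k}.$$
Letting $r\to0$, we see that $\sigma$ has a density obeying the same bound. Now apply H\"older's inequality.
\end{proof}

In particular,
\begin{equation}\label{small}
\PP(X\in A)\le K^C|A|^{1/k}.
\end{equation}
So $X$ almost surely avoids any given null set. Also, by conditioning on a horizontal part and projecting, we get the lower bound that we are trying to invert.

\begin{lemma}\label{lower}
If the point of a $K$-ruling lies in a union of lattice cubes of side $\delta$, then there are at least $K^{-C}\delta^{-k}$ cubes.
\end{lemma}

\section{Degree reduction}

In this section and the next, we consider a horizontal $K$-ruling in $\R^{k+1}$. We write points as $(x,z)\in\R^k\times\R$, and we write $Y=(X,Z)$.

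We need the polynomial partitioning theorem of Guth and Katz \cite{GK}. For any probability measure on $\R^{k+1}$ and any $D\ge1$, there is a non-zero polynomial of degree at most $D$ so that each component of the complement of its zero set has measure at most $CD^{-k-1}$. The usual proof by repeated bisection works for any Borel measure, if bisection means that each open side has at most half the mass. This form of the polynomial ham sandwich theorem follows from the usual one by mollifying and taking a limit.

\begin{deglemma}
Suppose that $Y$ lies in a union of at most $K\delta^{-k}$ lattice cubes of side $\delta$. For each $D\ge2$ there is a non-zero polynomial $P$ of degree at most $D$ so that
$$\PP\big(P(X,\cdot)\text{ has no zero in }[Z-\delta,Z+\delta]\big)\le K^CD^{-\frac1{k+1}}.$$
\end{deglemma}

\begin{proof}
Let $P$ partition the law of $Y$, and let $O$ run over the components of $\{P\ne0\}$. Let $p_O$ be the probability that the event in the lemma occurs and $Y\in O$.

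Let $A_O$ be the set of $x\in\R^k$ so that, for one of our cubes, the vertical fiber over $x$ is non-empty and lies in $O$. A fiber lies in at most one component, so $\sum_O|A_O|\le K$. Let $\mathcal L_O$ be the set of lines that meet $O$. A line meets at most $D+1$ components, so $\sum_Om_i(\mathcal L_O)\le D+1$.

On the event defining $p_O$, we have $X\in A_O$ and $L_i\in\mathcal L_O$ for all $i$. We bound $k$ factors of $p_O$ by the Kakeya Lemma and one factor by the partition:
$$p_O^{k+1}\le K^CD^{-k-1}|A_O|\prod_{i=1}^km_i(\mathcal L_O).$$
H\"older's inequality with $k+1$ equal exponents gives
$$\Big(\sum_Op_O\Big)^{k+1}\le K^CD^{-k-1}\cdot K\cdot(D+1)^k\le K^C/D.\qedhere$$
\end{proof}

We replace $P$ by the product of its distinct irreducible factors that involve $z$. By \eqref{small}, this does not change the probability in the lemma. We will only use the lemma when that probability is less than $1$, so there is at least one such factor.

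Let $\Delta(x)$ be the product of the leading coefficient and the discriminant of $P(x,\cdot)$. It is a non-zero polynomial of degree at most $CD^2$. Where $\Delta\ne0$, each real root of $P(x,\cdot)$ is simple and extends locally to an analytic function $\phi(x)$, which we call a {\it branch}. By implicit differentiation, for $1\le m\le C$,
\begin{equation}\label{implicit}
\partial_v^m\phi(x)=\frac{N_m(x,\phi(x),v)}{\partial_zP(x,\phi(x))^{2m-1}},
\end{equation}
where $N_m$ is a polynomial of degree at most $CD$. Here and below, $\partial_v^m\phi(x)$ means the $m^{th}$ derivative of $\phi(x+tv)$ at $t=0$.

\section{Derivatives along lines}

Next we show that when a line of the ruling passes near a branch, it usually follows the branch to high order. For the rest of the paper we set
$$d=(k+1)!\,.$$

\begin{derlemma}
Let $M\ge1$. Outside an event of probability $K^CD^C/M$, we have $\Delta(X)\ne0$, and every branch with $|\phi(X)-Z|\le\delta$ satisfies
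$$|\partial_{v_i}^m\phi(X)|\le M^{m}\delta\qquad(1\le i\le k,\quad 2\le m\le d+1).$$
\end{derlemma}

\begin{proof}
By \eqref{small}, $\Delta(X)\neq0$ almost surely. So we only need to consider lines $L$ with $|\pi u|\ge1/K$ such that $\Delta$ does not vanish identically on $\pi L$. Parametrize such a line as $(x_0+tv,z_0+ta)$, with $|v|=1$. Length on $L$ is at most $K\,dt$.

The zeros of $\Delta$ cut the $t$-axis into at most $D^C$ intervals, and over each interval there are at most $D$ branches. For one of these branches, put
$$e(t)=\phi(x_0+tv)-z_0-ta.$$
By \eqref{implicit} and B\'ezout's theorem in the $(t,z)$-plane, each of $e',\dots,e^{(d+1)}$ either vanishes identically or has at most $D^C$ zeros. So after subdividing into $D^C$ intervals, we may assume that $e,e',\dots,e^{(d)}$ are monotone.

On an interval where $e^{(m)}$ is monotone, the set where
$$|e^{(m)}|\le M^m\delta\quad\text{and}\quad|e^{(m+1)}|>M^{m+1}\delta$$
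has length at most $2/M$. If $|e(t)|\le\delta$ and the desired bound fails at $t$, then $t$ lies in one of these sets with $0\le m\le d$. Hence the bad points of $L$ have total length at most $KD^C/M$. Now apply $(*)$ for each $i$.
\end{proof}

\section{The rigidity lemma}

This section contains the step that bounds the degree. It concerns a single smooth function $\phi$, and it does not involve any bound on the size of $\phi$ or its gradient. Let $Q=[-1,1]^k$, and let $e_1,\dots,e_k$ be the coordinate vectors.

\begin{riglemma}
Let $0<\epsilon<1/C$ and $\eta>0$. Let $\phi$ be smooth near $Q$. Suppose that at each $x\in Q$ there are vectors $v_1,\dots,v_k$, which may depend on $x$, with
$$|v_i-e_i|\le\epsilon,\qquad|\partial_{v_i}^m\phi(x)|\le\eta\quad(2\le m\le d+1).$$
Then there is a polynomial $R(x,z)$, of degree at most $C$ and positive degree in $z$, with the following property. For all $x\in Q$ outside a set of measure $C\epsilon^{1/C}$, the polynomial $R(x,\cdot)$ has a real zero within $C\eta/\epsilon^2$ of $\phi(x)$.
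\end{riglemma}

To see the idea, suppose that $\epsilon=\eta=0$. If $S(x,z)$ has degree $d$, then $S(x,\phi(x))$ has degree at most $d$ in each variable. There are more choices of $S$ than there are functions of this kind, so some $S\neq0$ vanishes on the graph.

We need a stable form of this argument. Let $\|\cdot\|$ be the norm of the Sobolev space $H^{d+1}(Q)$. Let $\mathcal B$ be the space of polynomials on $\R^k$ with degree at most $d$ in each variable. The symbols $\xi_i^{d+1}$ have no common non-zero complex zero. Therefore the coercive inequality of Aronszajn and Smith \cite{S}, which holds on bounded Lipschitz domains, gives
$$\|g\|\le C\Big(\sum_i\|\partial_i^{d+1}g\|_{L^2(Q)}+\|g\|_{L^2(Q)}\Big).$$
The common kernel of the operators $\partial_i^{d+1}$ is $\mathcal B$. By Rellich's compactness theorem, it follows that
\begin{equation}\label{coercive}
\inf_{b\in\mathcal B}\|g-b\|\le C\sum_{i=1}^k\|\partial_i^{d+1}g\|_{L^2(Q)}.
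\end{equation}

\begin{proof}[Proof of the Rigidity Lemma]
The space of polynomials $S(x,z)$ of degree at most $d$ has dimension
$$\binom{d+k+1}{k+1}>\frac{(d+1)^{k+1}}{(k+1)!}>(d+1)^k=\dim\mathcal B.$$
So we can choose $S\ne0$ with $S(x,\phi(x))$ orthogonal to $\mathcal B$ in $H^{d+1}(Q)$. Put
$$g_j(x)=(\partial_z^jS)(x,\phi(x)).$$
Then $g_j=0$ for $j>d$. The $g_j$ are not all zero, because the highest non-zero $z$-derivative of $S$ is a polynomial in $x$ alone.

Fix $x\in Q$, let $v$ be one of the vectors $v_i$ at $x$, and put
$$e(t)=\phi(x+tv)-\phi(x)-t\partial_v\phi(x).$$
At $t=0$, the derivatives of $e$ of orders $0,\dots,d+1$ are bounded by $\eta$. Taylor expansion in $z$ gives the identity
$$(\partial_z^jS)\big(x+tv,\ \phi(x)+t\partial_v\phi(x)\big)=\sum_{l\ge0}\frac{(-e(t))^l}{l!}\,g_{j+l}(x+tv).$$
The left side is a polynomial in $t$ of degree at most $d$. Differentiating $d+1$ times at $t=0$, we get
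$$|\partial_v^{d+1}g_j(x)|\le C\sum_{l\ge1}\eta^l\sum_{|\alpha|\le d+1}|\partial^\alpha g_{j+l}(x)|.$$
Replacing $v_i$ by $e_i$ changes the left side by at most $C\epsilon|\nabla^{d+1}g_j(x)|$. We integrate the resulting pointwise inequality and use \eqref{coercive}:
\begin{equation}\label{system}
\inf_{b\in\mathcal B}\|g_j-b\|\le C\epsilon\|g_j\|+C\sum_{l\ge1}\eta^l\|g_{j+l}\|.
\end{equation}

Let $\lambda=\eta/\epsilon$. Choose $j$ to maximize $\lambda^j\|g_j\|$, and scale $S$ so that $\|g_j\|=1$. Then $\eta^l\|g_{j+l}\|\le\epsilon^l$. By \eqref{system}, there is $b\in\mathcal B$ with $\|g_j-b\|\le C\epsilon\le 1/2$. Since $g_0$ is orthogonal to $\mathcal B$, we must have $j\ge1$.

We now compare $g_j$ and $g_0$ pointwise. The polynomial $b$ has bounded degree and $\|b\|\ge1/2$. By the Remez inequality \cite{BG}, $|b|\ge2\epsilon^{1/2}$ outside a set of measure $C\epsilon^{1/C}$. Also $\|g_0\|\le\lambda^j$, by the choice of $j$. Applying Chebyshev's inequality to $g_j-b$ and to $g_0$, we see that outside a set of measure $C\epsilon^{1/C}$,
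$$|g_j(x)|\ge\epsilon^{1/2},\qquad|g_0(x)|\le\epsilon^{-1/2}\lambda^j.$$
At such a point, $S(x,\cdot)$ is not constant. Let $r$ be the distance from $\phi(x)$ to its nearest complex root. Factoring $S(x,\cdot)$ into linear terms gives $r^j|g_j(x)|\le d^j|g_0(x)|$. Hence
$$r\le d\lambda\epsilon^{-1/j}\le d\eta/\epsilon^2.$$

It remains to pass to a real zero. Let $S$ have degree $a\ge1$ in $z$, with leading coefficient $c(x)$. Let $R(x,z)$ be the resultant in $w$ of $S(x,z+w)$ and $S(x,z-w)$. It has bounded degree. Off the null set $\{c=0\}$,
$$R(x,z)=\pm c(x)^{2a}\prod_{\alpha,\beta=1}^a(\zeta_\alpha+\zeta_\beta-2z),$$
where the $\zeta_\alpha$ are the roots of $S(x,\cdot)$. These roots are permuted by complex conjugation. So the real part of each one is a zero of $R(x,\cdot)$.
\end{proof}

\section{The proofs of Theorems 1 and 2}

The Rigidity Lemma needs good directions at every point of a cube, while the Derivative Lemma only gives them at the random point $X$. We bridge this gap by observing that the existence of good directions is a semialgebraic condition. Quantifier elimination was used for a similar purpose by Katz and Rogers \cite{KR}.

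We use two facts from real algebraic geometry. The first is cylindrical decomposition with polynomial bounds \cite[Chapters 5 and 11]{BPR}. Suppose that $\Gamma\subset\R^k\times\R$ is the projection of a set defined by at most $C$ polynomial conditions, of degree at most $CD$, in at most $C$ variables. Then there is a non-zero polynomial $G(x)$ of degree at most $D^C$, divisible by $\Delta$, with the following property. Over any ball on which $G$ has no zero, the real roots of $P$ form analytic branches, and the graph of each branch is either contained in $\Gamma$ or disjoint from $\Gamma$. (Adapt the decomposition to $P$ and to the given conditions, and multiply $\Delta$ by the non-zero polynomials in $x$ that the elimination produces.)

The second is Wongkew's estimate \cite{W}. If $G\ne0$ and $0<s\le1$, then the points of $[-2,2]^k$ within $s$ of the zero set of $G$ have volume at most $C(\deg G)^ks$.

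\begin{lemma}\label{hyper}
Suppose that the point $(X,Z)$ of a horizontal $K$-ruling in $\R^{k+1}$ lies in a union of at most $K\delta^{-k}$ lattice cubes of side $\delta$. Then there are at most $K^C$ polynomials $R(x,z)$, of degree at most $C$ and positive degree in $z$, so that with probability at least $1-1/K$, one of the $R(X,\cdot)$ has a real zero within $K^C\delta$ of $Z$.
\end{lemma}

\begin{proof}
We will choose $D$, $M$, $\epsilon^{-1}$, and $\rho^{-1}$, in this order, each of the form $K^C$. We will discard four events, each of probability at most $1/(4K)$.

Choose $D$ so that the event in the Degree Reduction Lemma is this small. Then choose $M$ so that the event in the Derivative Lemma is this small. Put $\eta=M^{d+1}\delta$.

Consider the set of $(1/K)$-transverse $k$-tuples $w=(w_1,\dots,w_k)$ of unit vectors in $\R^k$. Let $\mathcal W$ be an $(\epsilon/K)$-net in this set, with $|\mathcal W|\le(K/\epsilon)^C$. We say that a branch $\phi$ is {\it $w$-good at $x$} if there are vectors $v_1',\dots,v_k'$ with
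$$|v_i'-w_i|\le\epsilon/K,\qquad|\partial_{v_i'}^m\phi(x)|\le\eta\quad(2\le m\le d+1).$$
Outside the two discarded events, there is a branch with $|\phi(X)-Z|\le\delta$ that is $w$-good at $X$ for some $w\in\mathcal W$.

By \eqref{implicit}, cylindrical decomposition applies to the set of $w$-good points $(x,\phi(x))$. It gives a polynomial $G_w$. Let $G$ be the product of the $G_w$, so that $\deg G\le(KD/\epsilon)^C$.

Tile $\R^k$ by cubes $q$ of side $\rho$ with centers $x_q$, and keep those that meet $[-1,1]^k$. Viewed as a matrix, each $w\in\mathcal W$ has $\|w^{-1}\|\le CK$. So for a suitable $s=CK\rho$,
$$q\subset x_q+s\,wQ\subset B(x_q,2ks)\qquad\text{for every }w\in\mathcal W.$$
Call $q$ {\it admissible} if $G$ has no zero in this ball. By Wongkew's estimate and \eqref{small}, once $\epsilon$ is fixed we can choose $\rho$ so that $s\le1$ and so that $X$ lies in an inadmissible cube with probability at most $1/(4K)$. This is the third discarded event.

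Let $q$ be admissible, and let $\phi$ be a branch over $q$ that is $w$-good at some point of $q$ for some $w$. Fix one such $w$. Then $\phi$ is $w$-good on the whole ball. We apply the Rigidity Lemma to
$$t\mapsto\phi(x_q+s\,wt),\qquad t\in Q.$$
The vectors $w^{-1}v_i'$ are within $C\epsilon$ of $e_i$, and the derivatives of order $m$ along them are at most $s^m\eta\le\eta$. So we get a polynomial $R_{q,\phi}$, which we write in the original coordinates. For $x\in q$ outside an exceptional set of volume $Cs^k\epsilon^{1/C}$, it has a real zero within $C\eta/\epsilon^2$ of $\phi(x)$.

There are at most $CD\rho^{-k}$ pairs $(q,\phi)$. So the exceptional sets have total volume at most $DK^C\epsilon^{1/C}$. This bound does not involve $\rho$ or $|\mathcal W|$. By \eqref{small}, we can therefore choose $\epsilon$, before $\rho$, so that $X$ is exceptional with probability at most $1/(4K)$. This is the fourth discarded event.

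Finally, $CD\rho^{-k}\le K^C$ and $\delta+C\eta/\epsilon^2\le K^C\delta$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Split the ruling into at most $C$ events as in Section 1, and discard those of probability less than $1/(2CK)$. Conditioning on any remaining event and permuting coordinates gives a horizontal $K^C$-ruling. It suffices to treat each of these with failure probability at most $1/(2K)$.

For $k<j\le n$, project to the coordinates $(x,y_j)$. The projection shrinks length on our lines by a factor of at most $K^C$. So it gives a horizontal $K'$-ruling in $\R^{k+1}$, covered by at most $K'\delta^{-k}$ cubes, where we take $K'=K^C\ge2nK$. Apply Lemma \ref{hyper} for each $j$.

Choose one polynomial $R_j$ from each of the resulting lists. Consider the complex solutions of
$$R_{k+1}(x,y_{k+1})=\dots=R_n(x,y_n)=0$$
at which all the leading coefficients in the variables $y_j$ are non-zero. The Zariski closure of this set has pure dimension $k$, and it has degree at most $C$ by B\'ezout's theorem. We get at most $K^C$ varieties in this way. By \eqref{small}, the leading coefficients are almost surely non-zero at $X$. So with probability at least $1-n/K'$, the point $Y$ lies within $K^C\delta$ of a real point of one of these varieties.
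\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $I$ be the number of pairs consisting of a cube of $E$ and a cylinder that meets it. Then $I\ge|\mathbb T|N/K$. Choose a cube with probability proportional to the number of cylinders that meet it. Independently choose a uniform point $Y$ in this cube and $k$ uniform cylinders $T_1,\dots,T_k$ that meet it. Let $L_i$ be the line through $Y$ parallel to $T_i$.

On the event $T_i=T$, the law of $Y$ is at most $1/I$ times Lebesgue measure on the cylinder of radius $1+\sqrt n$ with the same core as $T$. Foliate this cylinder by parallel lines. We see that the law of $(L_i,Y)$ is dominated by length integrated against a measure on lines of total mass $C|\mathbb T|/I\le CK/N$.

Now scale by $\delta=1/N$, and condition on the event that the lines are $(1/K)$-transverse. This event has probability at least $1/K$, so we get a $CK^2$-ruling. Lemma \ref{lower} gives $|E|\ge K^{-C}N^k$.

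If $|E|\le KN^k$, then Theorem 2 gives a variety whose $K^C\delta$-neighborhood contains $Y$ with probability at least $K^{-C}$. Condition on this event and apply Lemma \ref{lower} again. The neighborhood meets at least $K^{-C}N^k\ge K^{-C-1}|E|$ of the cubes, and a slightly larger neighborhood contains them.
\end{proof}

\section{Chains of lines}

We now fix a ruling as in Theorem 3. Let $\mu$ be the law of $Y$, and let $f_i(L,\cdot)$ be the density of $Y$ given $L_i=L$.

We define a Markov chain $Y_0,Y_1,\dots$, where $Y_0$ has law $\mu$. Given $Y_j$, choose $i\in\{1,\dots,k\}$ uniformly. Choose a line $L$ from the law of $L_i$ given $Y=Y_j$. Then choose $Y_{j+1}$ on $L$ with density $f_i(L,\cdot)$. Given $(i,L)$, the points $Y_j$ and $Y_{j+1}$ are independent and have the same law. So the chain is stationary and reversible.

Let $\PP_y$ be the law of the chain started at $y$. Let $U_m(y)$ be the smallest real algebraic set that contains $Y_m$ with $\PP_y$-probability one. It depends measurably on $y$, since in each degree its ideal is the kernel of a weighted moment matrix.

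\begin{lemma}\label{closure}
For $\mu$-almost every $y$, the following hold.

(i) Almost surely, the first $m$ lines of the chain lie in $U_m(y)$. In particular, $U_{m-1}(y)\subset U_m(y)$.

(ii) Every irreducible component of $U_m(y)$ contains $y$.

(iii) Almost surely, $U_l(Y_m)\subset U_{m+l}(y)$.
\end{lemma}

\begin{proof}
Fix an algebraic set $S$. A line either lies in $S$ or meets it in a finite set. So, almost surely on the event $Y_m\in S$, the last line lies in $S$, and hence $Y_{m-1}\in S$. Repeating this, the whole path up to time $m$ lies in $S$. Taking $S=U_m(y)$ gives (i). By minimality, each component of $U_m(y)$ contains $Y_m$ with positive probability, and this gives (ii). Part (iii) is the Markov property.
\end{proof}

The next lemma is the place where we use Theorem 2.

\begin{chainlemma}
If $c=c(n)$ is small enough, then $\dim U_{2k+1}(y)\le k$ for almost every $y$.
\end{chainlemma}

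\begin{proof}
Put $m=2k+1$, and suppose that the lemma fails. Then there are $k+1$ coordinates that are algebraically independent on $U_m(y)$ for a set of $y$ of positive measure. Choose $D=D(n)$ so that, on each variety supplied by Theorem 2, some non-zero polynomial of degree at most $D$ in these coordinates vanishes. Let $\Sigma$ be the unit sphere in the space of polynomials of degree at most $D$ in these coordinates.

We first show that part of $\mu$ gives little mass to the sublevel sets of these polynomials. Call a path of $m$ steps {\it $\tau$-tame} if its points lie in $B(0,1/\tau)$ and $f_i(L,Y_j)\le1/\tau$ at the start of each step. Consider the condition
\begin{equation}\label{tame}
\PP_y\big(\text{the path is $\tau$-tame and }|P(Y_m)|>\tau\big)>\tau.
\end{equation}
For fixed $y$ in our set, the polynomials $P\in\Sigma$ that satisfy it form an open set. These open sets increase to all of $\Sigma$ as $\tau\to0$. By compactness, there are $\tau>0$ and a set $B$ with $\mu(B)>0$ so that \eqref{tame} holds for all $y\in B$ and all $P\in\Sigma$.

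Let $0<a<b$. If $|P|>b$ somewhere on $L\cap B(0,1/\tau)$, then the Remez inequality shows that the part of this segment where $|P|\le a$ has length at most $C\tau^{-1}(a/b)^{1/D}$. So for the stationary chain,
$$\PP\big(\text{the path is $\tau$-tame},\ |P(Y_j)|\le a,\ |P(Y_{j+1})|>b\big)\le C\tau^{-2}(a/b)^{1/D}.$$
Given $\eta<\tau$, we apply this to consecutive terms of the geometric progression that goes from $\eta$ to $\tau$ in $m$ steps. Combining the result with \eqref{tame}, we get
\begin{equation}\label{decay}
\mu\big(B\cap\{|P|\le\eta\}\big)\lesssim\eta^{\frac1{mD}}\qquad\text{for all }P\in\Sigma.
\end{equation}
In this proof, the constant in $\lesssim$ may depend on the ruling.

Next we use Theorem 2 to contradict \eqref{decay}. For large $K_0$, there is positive probability that $Y\in B\cap[-K_0,K_0]^n$, that the lines are $(1/K_0)$-transverse, and that $f_i(L_i,Y)\le K_0$ for all $i$. Condition on this event and scale by $1/K_0$. We get a $K_1$-ruling for some fixed $K_1$.

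Its point lies in a set of dimension less than $k+c$. Cover this set by arbitrarily small dyadic cubes with $\sum(\text{side})^{k+c}\le1$. There are at most $\delta^{-k-c}$ cubes of each side $\delta$. Since $\sum\delta^c<1$ when the sum runs over small dyadic $\delta$, there are arbitrarily small $\delta$ for which the cubes of side $\delta$ have probability at least $\delta^c$. Condition on these cubes, and apply Theorem 2 with $K=\delta^{-2c}$.

We get a variety whose $\delta^{1-Cc}$-neighborhood had probability at least $\delta^{Cc}$ before the last conditioning. Undo the scaling, and choose $P\in\Sigma$ vanishing on the variety. The polynomials in $\Sigma$ are uniformly Lipschitz on bounded sets, so \eqref{decay} gives
$$\delta^{Cc}\lesssim\delta^{\frac{1-Cc}{mD}}.$$
The numbers $C$, $m$, and $D$ depend only on $n$. So if $c=c(n)$ is small enough, this fails as $\delta\to0$.
\end{proof}

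\section{The proof of Theorem 3}

We define $V(y)=U_k(y)$, and we check its properties one at a time.

\begin{lemma}\label{dimk}
For almost every $y$, $V(y)$ has dimension $k$.
\end{lemma}

\begin{proof}
The Chain Lemma gives the upper bound. For the lower bound, it suffices to rule out $\dim U_m(y)=\dim U_{m+1}(y)=l<k$.

In that case, an $l$-dimensional component $S$ of $U_m(y)$ is also a component of $U_{m+1}(y)$. By the minimality of $U_m(y)$, there is positive probability that $Y_m$ is a non-singular point of $S$ that lies on no other component of $U_{m+1}(y)$. Every line in $U_{m+1}(y)$ through such a point lies in the $l$-dimensional tangent plane of $S$.

On the other hand, choose $(L_1,\dots,L_k)$ from its law given $Y=Y_m$. By Lemma \ref{closure}(i), all these lines lie in $U_{m+1}(y)$. By stationarity, for almost every $y$ their directions are almost surely independent. This is a contradiction.
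\end{proof}

\begin{lemma}\label{invariant}
For almost every $y$, $V(y)$ is irreducible. Moreover, $V(Y_0)=V(Y_1)$ almost surely.
\end{lemma}

\begin{proof}
By Lemma \ref{closure}(iii), $V(Y_{k+1})\subset U_{2k+1}(Y_0)$. By the Chain Lemma, each $k$-dimensional component of $V(Y_{k+1})$ is therefore a component of $U_{2k+1}(Y_0)$. By Lemma \ref{closure}(ii), it contains $Y_0$.

Now reverse time. For almost every $y$, each $k$-dimensional component $S$ of $V(y)$ contains $Y_{k+1}$ with $\PP_y$-probability one. Hence
$$V(y)\subset U_{k+1}(y)\subset S\subset V(y).$$
Such a component exists by Lemma \ref{dimk}. So $V(y)$ is irreducible and equals $U_{k+1}(y)$. By Lemma \ref{closure}(iii) again, $V(Y_1)\subset V(Y_0)$. Both are irreducible of dimension $k$, so they are equal.
\end{proof}

Given $(i,L)$, the points $Y_0$ and $Y_1$ are independent with the same law. So Lemma \ref{invariant} shows that $V(Y)$ is almost surely a function of $L_i$, for each $i$. It contains $L_i$ by Lemma \ref{closure}(i). This proves part 1 of the theorem.

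Since $V$ is a function of $L_i$, conditioning on $V$ does not change the law of $Y$ given $L_i$. So for almost every value of $V$, the conditioned tuple is again a ruling. Up to a null set, any ruling is covered by countably many events, each of which gives a horizontal $K$-ruling for some $K$ after conditioning, scaling, and permuting coordinates. A set of $k$-dimensional Hausdorff measure zero has null projections to $\R^k$. So \eqref{small} shows that $Y$ avoids any such set. This proves part 2.

In particular, the points of $V$ that lie on $k$ independent lines in $V$ form a set of dimension $k$. The following lemma then finishes the proof. It is an instance of the familiar method of bounding a degree through orders of vanishing along rational curves, as in \cite{KMM}.

\begin{lemma}
Let $V$ be an irreducible real algebraic set of dimension $k$. Suppose that the points lying on $k$ independent lines in $V$ form a set of dimension $k$. Then $V$ has degree at most $k!$.
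\end{lemma}

\begin{proof}
The set in question is semialgebraic. By semialgebraic selection, it contains a relatively open piece of $V$ on which the lines can be chosen continuously. After shrinking the piece and changing coordinates, we may assume that it is an analytic graph over a ball around $0\in\R^k$, and that the projected directions $v_i(x)$ satisfy $v_i(0)=e_i$.

Let $g(x)$ be the restriction to this graph of a polynomial of degree at most $s$. Then $\partial_{v_i(x)}^{s+1}g(x)=0$ for all $x$ and $i$. Suppose that $g\ne0$, and let $h$ be the lowest non-zero homogeneous term of its Taylor series. Rescaling around $0$ gives $\partial_i^{s+1}h=0$ for every $i$. Therefore $g$ is determined by its Taylor coefficients at the $(s+1)^k$ monomials whose exponents are all at most $s$.

The graph is Zariski dense in $V$, so the Hilbert function of $V$ is at most $(s+1)^k$. Its leading term is $(\deg V)s^k/k!$. Hence $\deg V\le k!$.
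\end{proof}

\end{document}
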